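# Beating Stretch 3 for All-Pairs Shortest Paths in Weighted Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $G$ be an undirected graph with $n$ vertices, $m$ edges and non-negative real edge weights. Cohen and Zwick [SODA'97] approximated all distances in $G$ with stretch $3$ in $\tilde O(n^2)$ time. A smaller constant stretch in this time was known only for $m=\tilde O(n^{3/2})$. In dense graphs, stretch $3-\varepsilon$ took $n^{2+\Theta(\varepsilon)}$ time, by Akav and Roditty [ESA'21] and Roditty and Sapir [FSTTCS'25].

We obtain stretch $3-\Omega(1/k)$ in $\tilde O(n^2+mn^{2^{-k}})$ time, for every integer $k\ge1$. Hence, for every fixed $\gamma>0$, graphs with at most $n^{2-\gamma}$ edges admit a constant stretch below $3$ in $\tilde O(n^2)$ time. In arbitrary graphs, stretch $3-\varepsilon$ takes $\tilde O(n^{2+2^{-\Omega(1/\varepsilon)}})$ time, so the excess in the exponent drops exponentially.

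We use the *heavy-edge* technique of Kadria, Roditty and Vassilevska Williams [ESA'26] to reduce the problem to approximating the neighborhoods of $n$ vertex sets in an unweighted graph. We solve that problem with an exponentially better tradeoff than spanners give.

## 1 Introduction

Let $G=(V,E,\ell)$ be an undirected graph with $n$ vertices, $m$ edges and weights $\ell:E\to\mathbb R_{\ge0}$, and let $d$ be its distance function. An algorithm for All-Pairs Shortest Paths (APSP) has *stretch* $\alpha$ if it outputs estimates with $d(u,v)\le\hat d(u,v)\le\alpha\, d(u,v)$ for all $u,v\in V$. The output has size $n^2$, so the natural target is $\tilde O(n^2)$ time. (Throughout, $\tilde O$ hides a fixed power of $\log n$, independent of $k$.)

Cohen and Zwick [CZ01] reached this target with stretch $3$. Dor, Halperin and Zwick [DHZ00] showed that any stretch below $2$ is as hard as Boolean matrix multiplication. Baswana and Kavitha [BK10] obtained stretch $2$ in $\tilde O(n^2+m\sqrt n)$ time. Akav and Roditty [AR21] extended this to stretch $3-2/k$ in $\tilde O(n^2+n^{2-3/k}m^{2/k})$ time. For every constant $k$, this bound is quadratic only up to $m=\tilde O(n^{3/2})$.

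Fast matrix multiplication gives better exponents in dense graphs [DFK+24, RS25, SS26]. With the present multiplication bounds, however, these algorithms also stop being quadratic at about $n^{3/2}$ edges, and they need $n^{2+\Theta(\varepsilon)}$ time for stretch $3-\varepsilon$. Roditty and Sapir [RS25], and recently Saggi and Sapir [SS26], asked for the smallest constant stretch achievable in $\tilde O(n^2)$ time. The first thing to decide is whether it is below $3$.

**Question 1** (cf. [RS25, SS26]). *Can APSP in weighted undirected graphs be approximated with a constant stretch smaller than $3$ in $\tilde O(n^2)$ time?*

We show that it can, at every density that is polynomially below $n^2$. This follows from a new tradeoff, which holds for all graphs.

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. Given a weighted undirected graph and an integer $k\ge1$, one can compute in $\tilde O(n^2+mn^{2^{-k}})$ expected time, for all $u,v\in V$, an estimate with $d(u,v)\le\hat d(u,v)\le(3-c/k)\,d(u,v)$.*

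**Corollary 2.** *APSP in weighted undirected graphs can be approximated:*

1. *with stretch $3-\Omega(1/\log(1/\gamma))$ in $\tilde O(n^2)$ expected time, if $m\le n^{2-\gamma}$ and $0<\gamma\le1/2$;*
2. *with stretch $3-\varepsilon$ in $\tilde O(n^{2+2^{-\Omega(1/\varepsilon)}})$ expected time, for every $m$ and every $0<\varepsilon\le c$;*
3. *with stretch $3-\Omega(1/\log\log n)$ in $\tilde O(n^2)$ expected time, for every $m$.*

For comparison with item 3, the stretch of [AR21] in $\tilde O(n^2)$ time is $3-O(\log\log n/\log n)$.

The result has two limitations. Question 1 remains open for $m=n^{2-o(1)}$, where item 3 misses a constant gain by a $\log\log n$ factor. Also, the constant $c$ is very small, so the improvement in dense graphs is asymptotic. Section 4 gives a combinatorial algorithm with a weaker tradeoff and small constants.

**Approximate neighborhoods.** For a vertex set $S$ in an unweighted graph, let $\Gamma_r(S)$ be the set of vertices at distance at most $r$ from $S$. Most of our work goes into the following theorem.

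**Theorem 3.** *For every integer $k\ge1$ there is $\beta=O(k)$ with the following property. Given an unweighted undirected graph with $n$ vertices and vertex sets $S_1,\dots,S_n$, one can compute in $\tilde O(n^{2+2^{-k}})$ expected time sets $T_1,\dots,T_n$ with $\Gamma_1(S_j)\subseteq T_j\subseteq\Gamma_\beta(S_j)$ for all $j$.*

Running a BFS from every set in a spanner gives only $\beta=\Theta(2^k)$ in this time. Table 1 compares the bounds for APSP.

| Time | Estimate | Ref. | Comment |
|---|---|---|---|
| $\tilde O(n^2)$ | $3\delta$ | [CZ01] | |
| $\tilde O(n^2)$ | $2\delta+W_{uv}$ | [BK10, BKa07] | |
| $\tilde O(n^2+n^{2-3/k}m^{2/k})$ | $(3-2/k)\delta$ | [AR21] | $k=2,3$ in [BK10] |
| $\tilde O(n^{2.172})$ | $2\delta$ | [SS26] | Polynomial integer weights |
| $\tilde O(n^2+mn^{2/k})$ | $(3-\frac{2}{4k-3})\delta$ | Theorem 4 | Combinatorial |
| $\tilde O(n^2+mn^{2^{-k}})$ | $(3-c/k)\delta$ | Theorem 1 | |

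*Table 1: APSP in weighted undirected graphs. Here $\delta=d(u,v)$, and $W_{uv}$ is the largest edge weight on a shortest $u$–$v$ path.*

### 1.1 Related shortest paths problems

**$n$-Pairs Shortest Paths.** Kadria, Roditty and Vassilevska Williams [KRV26] introduced the heavy-edge technique to approximate $n$ prescribed distances. They try every edge as the heaviest edge of a path, and record in a table a walk through it between vertices near its endpoints. They then balance the resulting estimate against one whose error grows with $W_{uv}$. We take both ideas from them. Their algorithm spends $\tilde O(n^{2/k})$ time per pair, whereas APSP allows only $\tilde O(1)$.

**APSP in unweighted graphs.** Without weights, stretch $2$ is now achievable in $n^{2+o(1)}$ time ([DFK+24], see [SS26]). For pairs that are not too close, it is achievable in $\tilde O(n^2)$ time [Gup25, GS26]. The weighted problem has an additional hard case: a path made of one heavy edge and a few much lighter ones.

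**Paper organization.** Section 2 lists the known results that we use, and Section 3 outlines the proof. Section 4 is a warm-up. Section 5 derives Theorem 1 from Theorem 3, and Section 6 proves Theorem 3. Appendix A handles unbounded weights.

## 2 Preliminaries

We assume that $G$ is connected and that $n$ exceeds a large constant. Arithmetic on weights takes unit time, and logarithms are in base $2$. Our algorithms are always correct, and randomness affects only their running time. In Theorems 1 and 3 we may assume $k\le\lceil\log\log n\rceil$, since $n^{2^{-k}}\le2$ at this value.

**Lemma 1** ([BK10, BKa07]). *In $\tilde O(n^2)$ expected time one can compute symmetric estimates $\tilde d$ with $d(u,v)\le\tilde d(u,v)\le2d(u,v)+W_{uv}$ for all $u,v$, where $W_{uv}$ is the largest edge weight on a shortest path $P(u,v)$.*

For a pair $u\ne v$, let $(x,y)$ be the heaviest edge of $P(u,v)$, with $x$ on the side of $u$. Put
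$$\sigma_u=d(u,x),\qquad\sigma_v=d(y,v),\qquad\sigma=\sigma_u+\sigma_v=d(u,v)-W_{uv}.$$
In this notation, Lemma 1 says that
$$\tilde d(u,v)\le3d(u,v)-\sigma.\tag{1}$$

**Lemma 2** ([TZ05]). *Let $k\le\log n$. In $\tilde O(mn^{1/k})$ expected time one can compute sets $V=A_0\supseteq\dots\supseteq A_{k-1}\supsetneq A_k=\emptyset$ and, for every vertex $u$:*

- *a nearest vertex $p_i(u)\in A_i$ and its distance $h_i(u)$, for all $i<k$ (we set $h_k(u)=\infty$);*
- *the bunch $B(u)=\bigcup_i\{w\in A_i: d(u,w)<h_{i+1}(u)\}$ and the distances from $u$ to its vertices.*

*Every bunch has size $\tilde O(n^{1/k})$.*

For a single set $A\subseteq V$, let $p(u)$ be a vertex of $A$ nearest to $u$, and let $h(u)=d(u,p(u))$. The *cluster* of $x$ is $C(x)=\{u:d(u,x)<h(u)\}$.

**Lemma 3** ([TZ01], see also [DFK+24]). *Let $1\le Q\le n$. In $\tilde O(mQ)$ expected time one can compute a non-empty set $A$ of size $\tilde O(n/Q)$ whose clusters all have size $\tilde O(Q)$, together with $p$, $h$, the clusters, and $d(u,x)$ for all $u\in C(x)$.*

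**Lemma 4** ([BS07]). *For a fixed integer $j\ge1$, every graph with $a$ vertices has a subgraph with $O(a^{1+1/j})$ edges that stretches distances by at most $2j-1$. Such a $(2j-1)$-spanner can be found in expected linear time.*

**Lemma 5** ([Cop82], see [Wil14]). *If $r\le N^{0.17}$, then an $N\times r$ and an $r\times N$ matrix of $O(\log N)$-bit integers can be multiplied in $\tilde O(N^2)$ time.*

We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, and $\mathbf 1_X$ for the indicator vector of $X$.

## 3 Technical Overview

**The heavy edge.** By (1), the stretch is close to $3$ only when $\sigma$ is a small fraction of $d(u,v)$. In that case we can afford to stretch the two light ends of the path by a large factor $\beta$, provided that we pay little for the heavy edge. This gives stretch $3-\Omega(1/\beta)$.

As in [KRV26], we store walks through every edge in a table. Each entry must then be passed on to the pairs near its two endpoints. After rounding, passing on one column of the table amounts to approximating the neighborhood of one vertex set.

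**Approximate neighborhoods.** Suppose that the graph has degree about $D$. We have $\tilde O(n)$ time per set $S$, so we cannot read all $nD$ edges. We first contract groups of constant diameter, which leaves only $n/D^8$ vertices. A sample of $n$ random walks of length $t+1=O(k)$ then finds the vertices that a walk from $S$ is likely to reach.

The difficulty is to locate the few neighbors of $S$ that the sample misses. Let $M$ be the walk matrix. The vector $M^t\mathbf 1_S$ is noticeably positive at almost all vertices of $S$, so $M^{t+1}\mathbf 1_S$ is noticeably positive at all their neighbors. Few vertices with such a value escape the sample. Knowing these two vectors would therefore leave few vertices to scan.

If $M^t$ is close to a matrix of low rank, rectangular matrix multiplication approximates the two vectors for all $n$ sets at once. Otherwise, an argument of Arora, Barak and Steurer [ABS15] finds a fairly dense subgraph with polynomially fewer vertices. We remove its edges and treat it recursively. The logarithm of the number of vertices drops by a constant factor at each level. After $O(k)$ levels the subgraphs have $\mathrm{poly}(D)$ vertices, and a spanner suffices. This is the source of the exponential gain. The recursion duplicates vertices, and the initial contraction pays for the copies.

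## 4 Warm-up: $(3-\frac{2}{4k-3})$-approximation in $\tilde O(n^2+mn^{2/k})$ time

**Theorem 4.** *For every integer $1\le k\le\log n$, APSP in weighted undirected graphs can be approximated with stretch $3-\frac2{4k-3}$ in $\tilde O(n^2+mn^{2/k})$ expected time.*

For $m\le n^{2-\gamma}$ and fixed $0<\gamma\le1$, taking $k=\lceil2/\gamma\rceil$ gives stretch at most $3-2\gamma/9$ in $\tilde O(n^2)$ time.

In [KRV26], each input pair enumerates two bunches. We move both enumerations to the edges, so that a pair needs only $k^2$ lookups. Unset table entries are $\infty$.

**Algorithm 1.**

1. Compute $\tilde d$ (Lemma 1) and the bunches (Lemma 2).
2. For every edge $(x,y)$, in both directions, and all $w\in B(x)$ and $z\in B(y)$, set $H(w,z)\gets\min\{H(w,z),\ d(w,x)+\ell(x,y)+d(y,z)\}$.
3. Return $\hat d(u,v)=\min\{\tilde d(u,v),\ \min_{i,j<k}[h_i(u)+H(p_i(u),p_j(v))+h_j(v)]\}$.

*Proof of Theorem 4.* Step 2 takes $\tilde O(mn^{2/k})$ time, and step 3 takes $O(k^2n^2)$ time. Every finite entry of $H$ is the length of a walk, so $\hat d\ge d$.

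Fix $u\neq v$ and their heavy edge $(x,y)$. Let $i$ be the first index with $p_i(u)\in B(x)$. It exists because $A_{k-1}\subseteq B(x)$. For $i'<i$ we have $h_{i'+1}(x)\le d(x,p_{i'}(u))\le\sigma_u+h_{i'}(u)$, and so $h_{i'+1}(u)\le h_{i'}(u)+2\sigma_u$. Hence $h_i(u)\le2(k-1)\sigma_u$, as in [TZ01]. Likewise, some $j$ has $p_j(v)\in B(y)$ and $h_j(v)\le2(k-1)\sigma_v$. The entry written by the edge $(x,y)$ gives
$$\hat d(u,v)\le d(u,v)+2h_i(u)+2h_j(v)\le d(u,v)+4(k-1)\sigma.$$
Use this bound when $\sigma\le\frac{2}{4k-3}d(u,v)$, and use (1) otherwise. ∎

## 5 A $(3-c/k)$-approximation algorithm for APSP in weighted graphs

**Reminder of Theorem 1.** *Stretch $3-c/k$ is achievable in $\tilde O(n^2+mn^{2^{-k}})$ expected time.*

In this section all weights lie in $[1,n^4]$. Appendix A removes this assumption. Let $Q=n^{2^{-k-1}}$, and let $A$ be the set of Lemma 3. Let $\beta=O(k)$, with $\beta\geq 1$, be the value that Theorem 3 gives for the parameter $k+1$.

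A *table* is an array $H$ indexed by $A\times V$ such that $H(z,v)\ge d(z,v)$ and all finite entries lie in $[1,n^{O(1)}]$. The next lemma passes every entry on to the nearby rows.

**Lemma 6.** *Given $\tilde d$ and a table $H$, one can compute in $\tilde O(n^2)$ expected time a table $H'=\mathtt{Spread}(H)$ such that, for all $z,z'\in A$ and $v\in V$,*
$$H'(z,v)\le\tfrac43H(z',v)+6\beta\, d(z,z').$$

*Proof.* Start with $H'=H$, which covers the case $z=z'$. Let $\eta$ range over the powers of $4/3$ and $\rho$ over the powers of $2$, both from $1$ to $n^{O(1)}$. For each of these $O(\log^2n)$ pairs, do the following.

Form the unweighted graph on $A$ that joins $z$ and $z'$ when $\tilde d(z,z')\le\rho$. For each $v\in V$, let $S_v=\{z':H(z',v)\le\eta\}$. Apply Theorem 3 to these sets in batches of $|A|$. For every $z\in T_v$, set $H'(z,v)\gets\min\{H'(z,v),\eta+\beta\rho\}$. The time is $\lceil n/|A|\rceil\cdot\tilde O(|A|^2Q)=\tilde O(n^2)$.

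If $z\in T_v$, then $z$ is within distance $\beta\rho$ in $G$ of a vertex of $S_v$, so $d(z,v)\le\eta+\beta\rho$. Thus $H'$ is a table.

Now let $z\ne z'$ and $H(z',v)<\infty$. Take the least $\eta\ge H(z',v)$ and the least $\rho\ge\tilde d(z,z')$. Then $z\in\Gamma_1(S_v)\subseteq T_v$. The bound follows because $\eta\le\frac43H(z',v)$ and $\rho\le2\tilde d(z,z')\le6d(z,z')$. ∎

The algorithm fills a heavy-edge table and spreads it on both sides. Step 2a is the enumeration of adjacent clusters that also appears in [DFK+24].

**Algorithm 2.**

1. Compute $\tilde d$ (Lemma 1) and $A,p,h,C$ (Lemma 3). Set $\hat d\gets\tilde d$ and $H\gets\infty$.
2. For every edge $(x,y)$, in both directions:
   - (a) for all $u\in C(x)$ and $v\in C(y)$, set $\hat d(u,v)\gets\min\{\hat d(u,v),\ d(u,x)+\ell(x,y)+d(y,v)\}$;
   - (b) for all $v\in C(y)\cup\{p(y)\}$, set $H(p(x),v)\gets\min\{H(p(x),v),\ h(x)+\ell(x,y)+d(y,v)\}$.
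3. Let $H_1=\mathtt{Spread}(H)$.
4. Let $H_2(z',z)=H_1(z,z')$ for $z,z'\in A$, with all other entries $\infty$. Let $H_3=\mathtt{Spread}(H_2)$.
5. For all $u,v$, replace $\hat d(u,v)$ by the least of
$$\hat d(u,v),\quad h(u)+H_1(p(u),v),\quad h(v)+H_1(p(v),u),\quad h(u)+H_3(p(v),p(u))+h(v).$$

**Lemma 7.** *$d(u,v)\le\hat d(u,v)\le(3-\frac1{36\beta})\,d(u,v)$.*

*Proof.* The lower bound holds because $H,H_1,H_2,H_3$ are tables. For the upper bound, fix $u\ne v$ and their heavy edge $(x,y)$, and write $W=W_{uv}$. If $u\notin C(x)$, then
$$h(u)\le\sigma_u,\qquad h(x)\le2\sigma_u,\qquad d(p(u),p(x))\le4\sigma_u.$$
The analogous bounds hold if $v\notin C(y)$. There are three cases.

*Case 1: $u\in C(x)$ and $v\in C(y)$.* Step 2a finds $d(u,v)$ exactly.

*Case 2: exactly one of the two memberships holds.* By symmetry, assume $u\notin C(x)$ and $v\in C(y)$. Step 2b gives $H(p(x),v)\le W+2\sigma$. By Lemma 6,
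$$\hat d(u,v)\le\sigma_u+\tfrac43(W+2\sigma)+24\beta\sigma_u.$$

*Case 3: $u\notin C(x)$ and $v\notin C(y)$.* Step 2b gives $H(p(x),p(y))\le W+2\sigma$. By Lemma 6,
$$H_2(p(y),p(u))=H_1(p(u),p(y))\le\tfrac43(W+2\sigma)+24\beta\sigma_u.$$
A second application of Lemma 6 gives
$$\hat d(u,v)\le\sigma+\tfrac{16}9(W+2\sigma)+32\beta\sigma_u+24\beta\sigma_v.$$

In every case, $\hat d(u,v)\le2W+(5+32\beta)\sigma\le2d(u,v)+35\beta\sigma$. This proves the lemma when $\sigma\le d(u,v)/(36\beta)$. For larger $\sigma$, it follows from (1). ∎

**Lemma 8.** *Algorithm 2 runs in $\tilde O(n^2+mn^{2^{-k}})$ expected time.*

*Proof.* Step 1 takes $\tilde O(n^2+mQ)$ time. Step 2 takes $\tilde O(mQ^2)=\tilde O(mn^{2^{-k}})$ time. Steps 3–5 take $\tilde O(n^2)$ time by Lemma 6. ∎

Lemmas 7 and 8, together with Appendix A, prove Theorem 1.

**Remark.** There is also a reduction in the other direction. Given an instance of Theorem 3, join a new vertex $s_j$ to every vertex of $S_j$ by an edge of weight $W=\lceil3/\varepsilon\rceil$. Given estimates of stretch $3-\varepsilon$, let $T_j$ consist of the original vertices $y$ with $\hat d(s_j,y)<3W$. Then $\Gamma_1(S_j)\subseteq T_j$, because $(3-\varepsilon)(W+1)<3W$. Also $T_j\subseteq\Gamma_{2W}(S_j)$, because an $s_j$–$y$ path shorter than $3W$ uses exactly one new edge. So a positive answer to Question 1 for all densities would require a constant $\beta$ in $\tilde O(n^2)$ time.

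## 6 $O(k)$-approximate neighborhoods in $\tilde O(n^{2+2^{-k}})$ time

**Reminder of Theorem 3.** *Sets $T_j$ with $\Gamma_1(S_j)\subseteq T_j\subseteq\Gamma_{O(k)}(S_j)$, for $j=1,\dots,n$, can be computed in $\tilde O(n^{2+2^{-k}})$ expected time.*

We make no attempt to optimize constants. Let
$$t=600000k,\qquad D_0=\big\lceil\max\{n^{2^{-k}},16^t\}\big\rceil.$$
Since $k\le\lceil\log\log n\rceil$, we have $D_0=\tilde O(n^{2^{-k}})$. The main step is the following lemma about graphs with few vertices.

**Lemma 9.** *Let $D\ge D_0$ be an integer, and let $F$ be a graph with at most $n/D^8$ vertices and at most $2nD$ edges. Given $n$ sets $S\subseteq V(F)$, one can compute for each of them a set $T$ with $\Gamma_1(S)\subseteq T\subseteq\Gamma_{t+1}(S)$, in $\tilde O(n^2)$ expected time in total.*

### 6.1 Reducing the number of vertices

*Proof of Theorem 3, assuming Lemma 9.* Let $L$ be the input graph. Define the degree of an edge as the smaller of the degrees of its endpoints. At most $nD_0$ edges have degree below $D_0$, and we scan all of them for every set, in $O(n^2D_0)$ total time. The other edges form $O(\log n)$ classes. For $D=2^iD_0$, the class $E_D$ consists of the edges with degree in $[D,2D)$, so $|E_D|\le2nD$. We treat each class separately and return the union of the results.

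We use a standard grouping step, iterated in the manner of superclustering [EP04]. In a graph with $a$ vertices, greedily pick a maximal set of vertices of degree at least $q$ with pairwise disjoint neighborhoods. At most $a/q$ vertices are picked, and every vertex of degree at least $q$ is within distance $2$ of one of them. So in linear time we can partition the vertices of degree at least $q$ into at most $a/q$ groups, each with pairwise distances at most $4$.

Apply this step to $L$ with $q=D$. The resulting groups contain all endpoints of $E_D$, and there are at most $n/D$ of them. Let the *current graph* be the simple graph that $E_D$ induces on the groups.

Now perform three rounds, with $q=D,D^2,D^4$. A round begins with at most $n/q$ groups. It sets aside the at most $n$ edges of the current graph that touch a group of degree below $q$. It then merges the groups of degree at least $q$ into at most $n/q^2$ new groups, by the grouping step. The edges that were not set aside induce the next current graph.

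If the groups have diameter at most $b$ in $L$ before a round, they have diameter at most $5b+4$ after it. The successive bounds are $4,24,124,624$. The final graph $F$ has at most $n/D^8$ vertices and at most $2nD$ edges. Every edge of $E_D$ lies inside a group at some stage, or is represented by an edge that was set aside, or is represented by an edge of $F$.

For each $S_j$ and each stage, add to $T_j$ the groups that meet $S_j$ and the groups joined to them by an edge that was set aside. This takes $O(n)$ time per set. Then apply Lemma 9 to the sets of final groups that meet $S_1,\dots,S_n$, and add the groups that it returns. Finally, add $S_j$ itself.

Every neighbor of $S_j$ along an edge of $E_D$ has now been added. Every added vertex is within distance $\beta=625(t+2)=O(k)$ of $S_j$. ∎

For the rest of the section, fix $D$ and a non-empty graph $F$ as in Lemma 9. Put
$$R=D^{1/(420k)},\qquad\Lambda=64R^2,\qquad a_0=D^{350}.$$
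Since $D\ge16^t$, we have $R\ge2^{10}$, and hence $14\Lambda\le R^3\le D^{1/4}$.

### 6.2 Decomposing the graph into pieces

Let $P$ be a graph with $N$ nodes and a given upper bound $\Delta$ on its degrees. Let $M$ be its adjacency matrix divided by $\Delta$, and let $\nu=\lceil\log N/\log R\rceil$. The matrix $M$ is symmetric and non-negative, and its row sums are at most $1$. In particular, $\|M\|\le1$.

We call $P$ a *piece* if the following conditions hold.

- **(P1)** There is a map $\pi$ from the non-isolated nodes of $P$ to $V(F)$ that takes edges to edges.
- **(P2)** $N\ge a_0$ and $\Delta\le4D^3$, and every non-isolated node has degree at least $\Delta/16$.
- **(P3)** $\|M^\nu\mathbf 1_{\{x\}}\|^2\le N^{-0.97}$ for every node $x$. In particular, $\|M^\nu\|_F^2\le N^{0.03}$.

A node that violates (P3) leads to a small dense subgraph. The proof adapts the random walk argument of [ABS15], followed by Cheeger-type rounding.

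**Lemma 10.** *If $\|M^\nu\mathbf 1_{\{x\}}\|^2>N^{-0.97}$, then one can find in $\tilde O(N\Delta)$ time a non-empty set $X$ with $|X|\le\Lambda N^{0.97}$ that spans at least $\Delta|X|/\Lambda$ edges.*

*Proof.* Let $s=N^{0.97}$ and $\xi_i=M^i\mathbf 1_{\{x\}}$. For all $i\le\nu$ we have $\|\xi_i\|_1\le1$ and $\|\xi_i\|^2\ge\|\xi_\nu\|^2>1/s\ge R^{-\nu}$. Since $\|\xi_0\|=1$, some $i<\nu$ satisfies $\|\xi_{i+1}\|^2\ge\|\xi_i\|^2/R$. Let $v=(\xi_i+\xi_{i+1})/\|\xi_i\|$. All entries are non-negative, so
$$v^\top Mv\ge\frac{2\xi_{i+1}^\top M\xi_i}{\|\xi_i\|^2}\ge\frac2R,\qquad\|v\|\le2,\qquad\|v\|_1\le2\sqrt s.$$

Obtain $w$ from $v$ by zeroing the entries below $\zeta=1/(32R^2\sqrt s)$. The support of $w$ has size at most $\|v\|_1/\zeta\le\Lambda s$. Also $\|v-w\|^2\le\zeta\|v\|_1\le1/(16R^2)$. Therefore
$$w^\top Mw\ge v^\top Mv-\|v-w\|\,\|v+w\|\ge\frac1R\ge\frac{\|w\|^2}{4R}.$$
Thus $w\neq0$, and summing over the edges $yz$ of $P$ gives $\sum w_yw_z\ge\Delta\|w\|^2/(8R)$. Since $\sum\max(w_y,w_z)^2\le\Delta\|w\|^2$, the Cauchy–Schwarz inequality gives
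$$\sum\min(w_y,w_z)^2\ge\Delta\|w\|^2/\Lambda.$$

For $b>0$ let $X_b=\{y:w_y^2>b\}$. The left side above is the integral over $b$ of the number of edges spanned by $X_b$, and $\|w\|^2$ is the integral of $|X_b|$. So some non-empty $X_b$ has the required density.

To find such a set, compute $\xi_0,\dots,\xi_\nu$ exactly, using $\tilde O(1)$ bits per entry. For each $i$, sort the nodes by $\xi_i+\xi_{i+1}$ and test all prefixes. ∎

The next procedure takes a graph $F'$ together with a map to $F$ as in (P1). The graphs that it creates inherit this map.

**Algorithm 3:** $\mathtt{Decompose}(F')$, where $F'$ has $a$ vertices and $e$ edges.

1. If $a\le a_0$ or $e\le a$, output $F'$ as a *terminal graph* and return.
2. Let $\Delta=\lceil2e/a\rceil$. Split every vertex $v$ into $\lceil\deg(v)/\Delta\rceil$ nodes, and distribute its edges so that each node gets at most $\Delta$. This creates at most $2a$ nodes. Add isolated nodes to obtain a graph $P$ with exactly $N=2a$ nodes.
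3. For each node $x$ in turn, while $x$ violates (P3): find $X$ by Lemma 10, call $\mathtt{Decompose}(P[X])$, and delete the edges of $P[X]$ from $P$.
4. While some node has degree strictly between $0$ and $\Delta/16$, move its edges from $P$ to a set $E_{\rm low}$.
5. Output $P$. Call $\mathtt{Decompose}$ on the graph with vertex set $V(F')$ and the edges of $F'$ that correspond to $E_{\rm low}$.

The values $N$ and $\Delta$ stay fixed during steps 3 and 4.

**Lemma 11.** *In $\tilde O(n^2)$ expected time one can compute a subgraph $F_0\subseteq F$ with $O(n)$ edges, and pieces with $O(n/D)$ nodes in total, with the following property. Every edge of $F$ is the image of an edge of a piece, or has its endpoints within distance $699$ in $F_0$.*

*Proof.* Pad $F$ with isolated vertices to $\lceil n/D^2\rceil$ vertices, and run $\mathtt{Decompose}$ on it.

The recursion makes progress in two ways. In step 3,
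$$|X|\le2\Lambda a^{0.97}\le a^{0.98},$$
because $a^{0.01}\ge D^{3.5}$. In step 4 each node is emptied at most once, so
$$|E_{\rm low}|\le2a\Delta/16\le e/4+a/8\le e/2.$$

Every graph output in step 5 is a piece. Indeed, $\Delta\le4D^3$ in the first call, and $\Delta$ never grows in a recursive call. Step 4 ensures the degree condition. Deleting edges can only decrease the entries of $M^\nu$, so a node that satisfies (P3) continues to satisfy it.

Define the *size* of a call as the total number of nodes in the pieces and terminal graphs output by it and its descendants.

**Claim 11.1.** *If $a\le a_0^{(1/0.98)^i}$, then the call has size at most $R^{3i}\,a\,\max\{1,e/a\}^{1/8}$.*

*Proof.* We use induction on $i$. A call that stops in step 1 has size $a$, which covers $i=0$.

Otherwise, follow the chain of calls made in step 5. They all have $a$ vertices, and the last one is terminal. Let $\mu_0,\mu_1,\dots$ be the ratios of edges to vertices in the non-terminal calls of the chain. Then $\mu_0=e/a$ and $1<\mu_j\le\mu_0/2^j$, so $\sum_j\mu_j^{1/8}\le13\mu_0^{1/8}$.

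In call $j$, the graphs $P[X]$ are edge-disjoint, and each has at least $\Delta|X|/\Lambda$ edges. Hence $\sum|X|\le\Lambda a/2$. Each of them has at most $\Delta/2\le2\mu_j$ edges per vertex. By induction, the piece of call $j$ and its recursive calls in step 3 contribute at most
$$2a+\tfrac{\Lambda a}2R^{3(i-1)}(2\mu_j)^{1/8}\le(2+\Lambda R^{3(i-1)})\,a\mu_j^{1/8}.$$
Summing over $j$ and adding the terminal graph gives at most
$$(27+13\Lambda R^{3(i-1)})\,a\mu_0^{1/8}\le14\Lambda R^{3(i-1)}a\mu_0^{1/8}\le R^{3i}a\mu_0^{1/8}.\qquad\square$$

Since $0.98^{35}<1/2$ and $n\le D^{2^k}$, the claim applies to the first call with $i=35k$. That call has $a=O(n/D^2)$ and $e/a\le2D^3$, and we have $R^{105k}=D^{1/4}$. Its size is therefore
$$O(D^{1/4}\cdot nD^{-2}\cdot D^{3/8})=O(n/D^{11/8}).\tag{2}$$

To form $F_0$, take all edges of each terminal graph with $e\le a$. From every other terminal graph take a $699$-spanner, which has $O(a^{1+1/350})=O(aD)$ edges by Lemma 4. Let $F_0$ consist of the images of these edges. By (2), it has $O(n)$ edges. Every edge of $F$ ends up in exactly one piece or terminal graph, which proves the covering property.

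It remains to bound the time. Consider a call that outputs a piece with $N$ nodes. It extracts at most $\sum|X|\le\Lambda N$ sets, so it tests (P3) $O(\Lambda N)$ times. Each test or extraction costs $\tilde O(N\Delta)=\tilde O(nD)$, since $N=O(n/D^2)$. By (2), the total is $\tilde O(\Lambda\cdot nD\cdot n/D^{11/8})=\tilde O(n^2)$. The terminal graphs take $O(nD)$ expected time in total. ∎

### 6.3 Random walks in a piece

In a piece, the $t$-step walk has an accurate approximation of low rank. We build it from a polynomial in $M$ and the CountSketch matrix of [CCF04].

**Lemma 12.** *Let $P$ be a piece, and let $r=\lceil N^{0.1}\rceil$. In $\tilde O(N^2)$ time one can compute random matrices $Y$ of size $N\times r$ and $J$ of size $r\times N$ such that, for every fixed $f\in\{0,1\}^N$,*
$$\mathbb E\,\|YJf-M^tf\|^2\le18N/D^{14}.$$
*Each column of $J$ has one non-zero entry, equal to $\pm1$. The entries of $N^3Y$ are $O(\log N)$-bit integers.*

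*Proof.* Let $K=\lceil N^{0.03}\rceil$ and
$$\Phi=M^t\big(I-(I-M^{2\nu})^K\big).$$
Let $\lambda=R^{-1/200}$. Then $\lambda^t=D^{-t/(84000k)}\le D^{-7}$. Since $R^\nu\le NR\le N^2$, we also have $\lambda^{2\nu}\ge N^{-0.02}$.

Each eigenvalue $\mu\in[-1,1]$ of $M$ gives the eigenvalue $\mu^t(1-\mu^{2\nu})^K$ of $M^t-\Phi$. If $|\mu|\le\lambda$, this is at most $D^{-7}$. Otherwise it is at most $\exp(-K\lambda^{2\nu})\le\exp(-N^{0.01})\le D^{-7}$. Hence
$$\|M^t-\Phi\|\le D^{-7}.\tag{3}$$
Moreover, $0\le1-(1-\mu^{2\nu})^K\le\min\{1,K\mu^{2\nu}\}$. So $\|\Phi\|\le1$, and by (P3),
$$\|\Phi\|_F^2\le K\|M^\nu\|_F^2\le2N^{0.06}.$$

In each column of $J$, independently, place a uniformly random sign in a uniformly random row. For any fixed vector $\phi$, expanding the square and using the independence of the signs gives
$$\mathbb E\big(\phi^\top(J^\top J-I)f\big)^2=\frac1r\sum_{x<y}(\phi_xf_y+\phi_yf_x)^2\le\frac2r\|\phi\|^2\|f\|^2.$$
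Summing over the rows $\phi$ of $\Phi$ and using $N\ge D^{350}$, we get
$$\mathbb E\,\|\Phi J^\top Jf-\Phi f\|^2\le4N^{-0.04}\cdot N\le4N/D^{14}.\tag{4}$$

Let $Y$ be $\Phi J^\top$ with its entries rounded to multiples of $N^{-3}$. Since $\|Jf\|_1\le N$, the rounding changes each entry of $\Phi J^\top Jf$ by at most $N^{-2}\le D^{-7}$. Together with (3) and (4), this bounds the expected squared error by $3(1+4+1)N/D^{14}$.

The matrix $\Phi$ is a polynomial of degree $\tilde O(N^{0.03})$ in $M$. So $\Phi J^\top$ can be computed exactly with $\tilde O(rN^{0.03})$ products of $M$ with a vector, on numbers of $\tilde O(N^{0.03})$ bits. Including the rounding, this takes $\tilde O(N^{1.2}\Delta)=\tilde O(N^2)$ time. ∎

### 6.4 Computing the neighborhoods

Apply Lemma 11 to $F$, and Lemma 12 to every piece. Let $N_{\rm tot}=O(n/D)$ be the total number of nodes in the pieces, and put
$$\tau=D^{-3},\qquad\theta=1/(8D^6).$$

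For an input set $S$ and a piece $P$, let $f$ be the indicator vector of the non-isolated nodes $x$ with $\pi(x)\in S$, and let $g=YJf$. We compute $g$ and $Mg=(MY)Jf$ **exactly**, for all $n$ sets together.

To do so, compute each vector $Jf$ in $O(N)$ time, and collect these vectors in an $r\times n$ matrix. Multiply this matrix by $Y$ and by $MY$, after clearing denominators, with $O(\lceil n/N\rceil)$ applications of Lemma 5. Over all pieces this takes $\tilde O(nN_{\rm tot})=\tilde O(n^2)$ time. Each set is then handled separately.

**Algorithm 4:** $\mathtt{Neighborhood}(S)$.

1. Let $T$ be the set of vertices within distance $699$ of $S$ in $F_0$. If there are no pieces, return $T$.
2. Sample $n$ independent walks of $t+1$ steps. A walk starts at one of the $N_{\rm tot}$ nodes, chosen uniformly. In each step it moves to each neighbor with probability $1/\Delta$, and dies with the remaining probability. If it starts at a node with $f=1$ and survives to end at $y$, add $\pi(y)$ to $T$.
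3. Let $U$ be the set of non-isolated nodes $y$, over all pieces, with $\pi(y)\notin T$ at this point.
4. In every piece:
   - (a) Let $\hat g$ be $g$ with all entries below $-\theta$ replaced by $0$. Obtain $M\hat g$ from $Mg$ by scanning the edges of the nodes whose entries changed.
   - (b) Scan every node $x$ with $f(x)=1$ and $g(x)<\tau$, and add the images of its neighbors to $T$.
   - (c) Scan every node $y\in U$ with $(M\hat g)(y)\ge\theta$, and add $\pi(y)$ to $T$ if $y$ has a neighbor with $f=1$.
5. Return $T$.

**Lemma 13.** *For every outcome of the random choices, $\Gamma_1(S)\subseteq T\subseteq\Gamma_{t+1}(S)$.*

*Proof.* By (P1), every vertex added to $T$ is the end of a walk in $F$ from $S$ of length at most $t+1$.

For the other inclusion, step 1 adds $S$ and handles every edge of $F$ that is not the image of an edge of a piece. So let $xy$ be an edge of a piece with $f(x)=1$. If $y\notin U$, then $\pi(y)\in T$ already. If $g(x)<\tau$, then step 4b adds $\pi(y)$. Otherwise $\hat g(x)\ge\tau$, and all entries of $\hat g$ are at least $-\theta$. Since $\Delta\le4D^3$,
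$$(M\hat g)(y)\ge\tau/\Delta-\theta\ge\theta,$$
so step 4c adds $\pi(y)$. ∎

**Lemma 14.** *Given $g$ and $Mg$ for all pieces, Algorithm 4 runs in $\tilde O(n)$ expected time.*

*Proof.* Everything except the scans in step 4 takes $\tilde O(n)$ time. A scan costs $\tilde O(D^3)$, and $N_{\rm tot}=O(n/D)$. So it suffices to show that the expected number of scans is $O(N_{\rm tot}/D^2)$.

In a piece, let $g^*=M^tf$ and $\mathcal E=\|g-g^*\|^2/\theta^2$. By Lemma 12, $\mathbb E[\mathcal E]=O(N/D^2)$. Since $g^*\ge0$, we also have $\|\hat g-g^*\|\le\|g-g^*\|$.

*Step 4a.* A scanned node has $|g(x)-g^*(x)|>\theta$. There are at most $\mathcal E$ such nodes.

*Step 4b.* A scanned node with $g^*(x)\ge2\tau$ has $|g(x)-g^*(x)|>\tau\ge\theta$, so there are at most $\mathcal E$ of these. The others lie in $Z=\{x:f(x)=1,\ g^*(x)<2\tau\}$. By (P2), a walk from a non-isolated node survives each step with probability at least $1/16$. As $t$ is even and $f\ge\mathbf 1_Z$,
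$$2\tau|Z|\ge\mathbf 1_Z^\top M^tf\ge\|M^{t/2}\mathbf 1_Z\|^2\ge\frac{\|M^{t/2}\mathbf 1_Z\|_1^2}N\ge\frac{|Z|^2}{16^tN}.$$
Since $16^t\le D$, this gives $|Z|\le2N/D^2$.

*Step 4c.* A scanned node $y$ satisfies $(M(\hat g-g^*))(y)\ge\theta/2$ or $(Mg^*)(y)\ge\theta/2$. Since $\|M\|\le1$, at most $4\mathcal E$ nodes are of the first kind.

We count the nodes of the second kind over all pieces together. One walk of step 2 adds a given vertex $z\in V(F)$ with probability
$$q_z=\frac1{N_{\rm tot}}\sum_P\ \sum_{y\in P:\ \pi(y)=z}(Mg^*)(y).$$
All $n$ walks miss $z$ with probability $(1-q_z)^n$, and $q(1-q)^n\le1/n$ for every $q\in[0,1]$. Therefore
$$\mathbb E\sum_{y\in U}(Mg^*)(y)\le N_{\rm tot}\sum_zq_z(1-q_z)^n\le\frac{N_{\rm tot}\,|V(F)|}n\le\frac{N_{\rm tot}}{D^8}.$$
Dividing by $\theta/2$, the expected number of nodes of the second kind in $U$ is at most $16N_{\rm tot}/D^2$.

Adding these bounds over all pieces gives $O(N_{\rm tot}/D^2)$ scans in expectation. ∎

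Lemmas 11–14 prove Lemma 9, and this completes the proof of Theorem 3.

## A Arbitrary non-negative weights

We use a standard contraction argument (see [KS97, BKW19]). Contract all edges of weight $0$ and compute a minimum spanning tree. Let $b_1$ be the smallest weight of a tree edge. Let $b_{i+1}$ be the smallest weight of a tree edge that is at least $nb_i$, as long as one exists.

Form $G_i$ by contracting the edges lighter than $b_i/n^2$ and deleting the edges of weight at least $n^2b_i$. Discard loops and isolated vertices, and keep only the lightest of any parallel edges. After scaling, the weights of $G_i$ lie in $[1,n^4]$.

Each edge appears in at most four of the graphs $G_i$. By the cut property, every vertex of $G_i$ is incident to a tree edge with weight in $[b_i/n^2,n^2b_i)$. So these graphs have at most $8n$ vertices and $4m$ edges in total. Running Algorithm 2 on all their components takes $\tilde O(n^2+mn^{2^{-k}})$ expected time, because the weight range affects only the $O(\log^2n)$ choices in Lemma 6. Let $\hat d_i$ be the estimates obtained for $G_i$.

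For $u\ne v$, let $b$ be the largest weight on the tree path between them. Then $b\le d(u,v)<nb$. There is an index $i$ with $b_i\le b<nb_i$. These indices, and the images of all vertices in all the graphs $G_i$, can be computed in $\tilde O(n^2)$ time.

Since $d(u,v)<n^2b_i$, no edge of a shortest $u$–$v$ path is deleted for being too heavy. Conversely, a simple path in $G_i$ expands to a path in $G$ with fewer than $n$ contracted edges. Hence
$$d_{G_i}(u,v)\le d(u,v)\le d_{G_i}(u,v)+b_i/n.$$
We return $\hat d_i(u,v)+b_i/n$, which is at least $d(u,v)$. By Lemma 7 and $b_i\le d(u,v)$, its stretch is at most
$$3-\frac1{36\beta}+\frac1n\le3-\frac1{72\beta},$$
where the last step uses $\beta=O(\log\log n)$. Since $\beta=O(k)$, this is at most $3-c/k$ for an absolute constant $c>0$. ∎
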